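\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{claim}{Claim}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\MI}{\mathbf{I}}
\newcommand{\Rd}{\mathsf{Read}}
\newcommand{\Wr}{\mathsf{Write}}
\newcommand{\Inc}{\mathsf{Inc}}
\newcommand{\Cnt}{\mathsf{Count}}
\newcommand{\buf}{\mathsf{buf}}
\newcommand{\Adv}{\mathsf{Adv}}
\newcommand{\polylog}{\mathrm{polylog}}

\title{On the Read and Write Complexity of Memory Checking}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A memory checker lets a client with $p$ bits of private state keep an array of $n$ cells on an untrusted server. Every read must return the value last written or report a failure. The cost of an operation is the number of $w$-bit server cells that it probes.

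For polylogarithmic $w$, Boyle, Komargodski, and Vafa (STOC 2024) proved that the known cost of $O(\log n/\log\log n)$ is optimal when the soundness error is inverse polynomial. For constant soundness error, known as covert security, they proved this (Eurocrypt 2025) only for checkers whose reads change neither the server's memory nor the private state. They also showed that cheap reads force expensive writes, which leaves open whether cheap writes force expensive reads.

We settle both questions. Our first result is that every checker with a constant gap between completeness and soundness error, with amortized read cost $q_r$ and write cost $q_w$, satisfies $q_r=\Omega\big(\log(n/p)/\log((q_r+q_w)w)\big)$. Nothing is assumed about how reads behave. For soundness error $2^{-\lambda}$ the bound grows by a further factor of $1+\lambda/w$. The proof carries the method of Block et al.\ (CCC 2023), which turns relaxed local decoders into ordinary ones, over to a dynamic setting.

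Our second result is that cheap writes do not force expensive reads. With words of $\log^{2+\eta}n$ bits, for any constant $\eta>0$, we construct a checker that makes \emph{seven} probes per write and $O(\log n/\log\log n)$ per read, in the worst case. Earlier checkers with constant write cost needed $n^{\Omega(1)}$ probes per read. For such words, our two results determine the trade-off between reads and writes up to constant factors.
\end{abstract}

\section{Introduction}\label{sec:intro}

Memory checkers, introduced by Blum, Evans, Gemmell, Kannan, and Naor \cite{BEGKN94}, allow a client to use a large memory that it does not trust. The checker sits between the client and a storage server. It keeps a small private state, and it translates each operation of the client into a few accesses to the server. If the server cheats, the checker may give up, but it must not pass a wrong value to the client. This is the basic model for the integrity of outsourced storage.

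The main \emph{parameters} are the size of the private state and the number of server accesses per operation. We count reads and writes separately, since one kind of operation is often far more frequent than the other.

\begin{definition}\label{def:checker}
A \emph{memory checker} is a randomized algorithm that serves operations $\Rd(i)$ and $\Wr(i,x)$, one at a time, on an array of $n$ logical cells that initially hold $0$. Between operations it retains only a private state of $p\ge1$ bits. During an operation it may \emph{probe}, that is, fetch or overwrite, cells of the server's memory. These cells and their addresses have $w\ge\log n$ bits. The checker may answer any operation with $\bot$.
\begin{enumerate}
\item (Completeness $c$) For every sequence of operations, if the server is honest, then each read returns the current value of its logical cell with probability at least $c$.
\item (Soundness error $s$) For every efficient adversary that chooses the operations and plays the server, the probability that some read returns neither the current value nor $\bot$ is at most $s$.
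\item (Cost) Let $q_r,q_w\ge1$. The checker has \emph{worst-case cost} $(q_r,q_w)$ if every read makes at most $q_r$ probes and every write at most $q_w$. It has \emph{amortized cost} $(q_r,q_w)$ if, with an honest server, every sequence of $R$ reads and $W$ writes takes at most $q_rR+q_wW$ probes in expectation.
\end{enumerate}
A checker has \emph{read-only reads} if a read that does not fail changes neither the server's memory nor the private state.
\end{definition}

In this discussion, take $w=\polylog(n)$ and $p\le n^{1-\Omega(1)}$. Assuming one-way functions, Blum et al.\ achieved $O(\log n)$ probes per operation, and Papamanthou and Tamassia \cite{PT11} achieved $O(\log n/\log\log n)$. Dwork, Naor, Rothblum, and Vaikuntanathan \cite{DNRV09} showed that, for any $d$, either kind of operation can be made to cost $O(\log_d n)$ if the other costs $O(d\log_d n)$. They also proved a lower bound of $\Omega(\log n/\log\log n)$ for deterministic, non-adaptive checkers.

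The first lower bound for unrestricted, computationally secure checkers came fifteen years later. Boyle, Komargodski, and Vafa \cite{BKV24} proved that $\Omega(\log n/\log\log n)$ probes are necessary when the soundness error is inverse polynomial in $n$. They also proved a trade-off, according to which $q_r=O(1)$ forces $q_w=n^{\Omega(1)}$. Two questions remained.

The first concerns \emph{covert security} \cite{AL10}, where the soundness error is a constant and the server is deterred by the risk of being caught. The bound of \cite{BKV24} gives nothing here, because reducing the error by repetition would already cost a factor of $\log n$. A second paper of the same authors \cite{BKV25} proves the lower bound for constant error, but only for checkers with read-only reads. This excludes checkers that move data when it is read, as oblivious RAMs do, and even checkers that cache what they have read. Can such checkers beat $\log n/\log\log n$?

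The second concerns the other end of the trade-off. The constructions of \cite{DNRV09} are symmetric in reads and writes, but the lower bound of \cite{BKV24} is not. Does $q_w=O(1)$ force $q_r=n^{\Omega(1)}$?

\subsection{Our results}

The answer to both questions is no. Our first contribution is a lower bound for all checkers.

\begin{restatable}{theorem}{lowerbound}\label{thm:lower}
Fix $\gamma>0$. Consider a memory checker with completeness $c$, soundness error $s$, and amortized cost $(q_r,q_w)$, and let $q=q_r+q_w$. Suppose that $c-s\ge\gamma$, that $s\le2^{-\lambda}$ for some $0\le\lambda\le n$, and that $qw\le(n/p)^{1/2}$. Then
\[
q_r=\Omega_\gamma\left(\Big(1+\frac{\lambda}{w}\Big)\cdot\frac{\log(n/p)}{\log(qw)}\right).
\]
If $qw=(n/p)^{o(1)}$, then also $q_r\ge(c-s-o(1))\cdot\log(n/p)/\log(qw)$.
\end{restatable}

The theorem holds whatever cryptography the checker uses, and also in the random oracle model. Taking $\lambda=0$ removes the assumption from \cite{BKV25}.

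\begin{corollary}\label{cor:covert}
Let $w=\polylog(n)$, $p\le n^{1-\Omega(1)}$, and $c-s=\Omega(1)$. Then $q_w=\polylog(n)$ implies $q_r=\Omega(\log n/\log\log n)$, and $q_r=O(1)$ implies $q_w=n^{\Omega(1)}$.
\end{corollary}

Theorem~\ref{thm:lower} also improves on \cite{BKV24} when the soundness error is small. It allows the cost of reads to be charged to writes, and it has the extra factor $1+\lambda/w$. That factor says that a read must transfer $\Omega(\lambda\log(n/p)/\log(qw))$ bits, as if it fetched a full authentication tag from every level of a tree.

Our second contribution is a matching construction. It uses a pseudorandom function $F$ with $\kappa$-bit keys and distinguishing advantage $\Adv_F$. For an integer $\lambda\ge1$, call a checker \emph{$\lambda$-secure} if it has completeness $1$, soundness error at most $2^{-\lambda}+\Adv_F$, and read-only reads. In all of our upper bounds, $n$ is sufficiently large, a logical cell has at most $w/4$ bits, $q_w$ is an integer, and
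\begin{equation}\label{eq:standing}
p\ge2\kappa+C\log n,\qquad q_ww\le(n/p)^{1/5},
\end{equation}
where $C$ is a sufficiently large constant.

\begin{restatable}{theorem}{sevenprobes}\label{thm:seven}
Fix $\eta\in(0,1)$. If $w\ge\max\{4\lambda,\log^{2+\eta}n\}$ and $q_w\ge7$, then there is a $\lambda$-secure checker that uses $O(n)$ server cells and has worst-case cost $(q_r,q_w)$, where
\[
q_r\le\frac{\log(n/p)}{\log(q_ww)-2\log\log n-O(1)}+O_\eta(1)
=O_\eta\left(\frac{\log(n/p)}{\log(q_ww)}\right).
\]
\end{restatable}

In particular, seven probes per write are compatible with $O(\log n/\log\log n)$ probes per read. As far as we know, every earlier checker with polylogarithmic word size and read cost makes $\Omega(\log n/\log\log n)$ probes per write. For shorter words we still meet the lower bound, with somewhat more expensive writes.

\begin{restatable}{theorem}{shortwords}\label{thm:short}
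For every $\eta\in(0,1)$ there is a constant $C$ with the following property. If $w\ge C\log n$ and
\[
q_w\ge C\Big(1+\frac{\lambda}{w}\Big)\Big(1+\frac{\log^{1+\eta}n}{\sqrt w}\Big),
\]
then there is a $\lambda$-secure checker with worst-case cost $(q_r,q_w)$, where
$q_r=O_\eta\big((1+\lambda/w)\log(n/p)/\log(q_ww)\big)$.
\end{restatable}

Thus, even if $w=\Theta(\log n)$ and $\lambda=O(\log n)$, writes can cost $O(\log^{1/2+\eta}n)$ while reads cost $O(\log n/\log\log n)$. Combining the upper and lower bounds gives the optimal trade-off.

\begin{restatable}{corollary}{tradeoff}\label{cor:tight}
Assume the hypotheses of Theorem~\ref{thm:seven} or Theorem~\ref{thm:short}, with $\lambda\ge2$ and $\Adv_F\le2^{-\lambda}$. Among checkers with completeness $2/3$, soundness error $2^{1-\lambda}$, and write cost $q_w$, the least possible read cost is
\[
\Theta\left(\Big(1+\frac{\lambda}{w}\Big)\cdot\frac{\log(n/p)}{\log(q_ww)}\right),
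\]
for both worst-case and amortized costs. In the setting of Theorem~\ref{thm:seven}, suppose further that $\lambda\to\infty$, that $(\log n)^{\omega(1)}\le q_ww\le(n/p)^{o(1)}$, and that completeness $1-o(1)$ is required. Then the least possible read cost is $(1+o(1))\log(n/p)/\log(q_ww)$.
\end{restatable}

\subsection{Overview of techniques}

\subsubsection{Lower Bounds for General Memory Checkers}

A read resembles the decoder of a relaxed locally decodable code (RLDC) \cite{BGHSV06}. It must be correct on an intact encoding, and it may output $\bot$ on a corrupted one. We start from the lower bound for two-query RLDCs of Block, Blocki, Cheng, Grigorescu, Li, Zheng, and Zhu \cite{BBCGLZZ23}, whose idea is to remove the relaxation.

After restricting part of the message, they isolate a small set of positions such that runs avoiding this set never abort. They overwrite the set with its contents in a codeword that has the opposite value at the index being decoded. Completeness dictates the outcome of some runs on this hybrid word, and soundness forces the other runs to be informative. The result is an ordinary decoder, and a known lower bound applies to it. We follow this plan, with a different choice of hybrid.

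\paragraph{Restricting to an epoch.} The set in \cite{BBCGLZZ23} consists of the codeword bits that one message bit can fix, and its properties rely on there being two queries. We classify cells by the time of their last modification instead, as in the chronogram method of Fredman and Saks \cite{FS89}. Write $1$ to random addresses, and divide the writes into $T$ epochs of geometrically decreasing length. Our restriction fixes everything that happened before one epoch. The remaining message is the list of addresses written during that epoch.

\paragraph{The hybrid memory.} Take the memory as it was before the epoch, and overwrite the few cells modified after the epoch with their current contents. The server can build this hybrid by remembering old values. It differs from the true memory only in the cells last modified during the epoch. If $q_r\ll T$, then for some epoch a read at a random address usually avoids those cells. By completeness, it then returns $0$ on the hybrid.

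\paragraph{Removing the relaxation.} Interpret the output $0$ as ``not written during the epoch'', and any other output, including $\bot$, as ``written during the epoch''. This test never aborts. We have just seen that it is usually right on a random address. By soundness, it is usually right on an address of the epoch. However, all that it knows about the epoch comes from the private state and the few later cells, which together hold much less than one bit per address. No membership test can work with so little information.

This argument examines a single read, so it does not matter what reads modify. To handle amortized costs, we examine a read at a random time. To gain the factor $1+\lambda/w$, we let the adversary also guess $b$ cells of the epoch, which succeeds with probability $4^{-wb}$.

\subsubsection{Checkers with Constant Write Cost}

\paragraph{Buffering the version numbers.} As in \cite{BEGKN94,DNRV09,PT11}, every cell is authenticated together with a version number, and the version numbers are kept in a tree. In those constructions a write updates a whole path. We postpone the updates with buffers, as in external-memory search trees \cite{Arge03,BF03}. A word can hold as many pending updates as the tree has levels. Each write moves one such batch down one level, which is just enough to keep up.

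\paragraph{Writing without checking freshness.} A write must give its data the next version number, but finding the true version would cost as much as a read. So the write accepts any authentic version that the server shows, and adds one. If that version was stale, the cell falls behind its true count and can never catch up. Every later read of the cell then fails. The same observation lets us stack several short trees, which is how we handle short words.

\section{Open Questions}\label{sec:open}

\paragraph{Short words and very cheap writes.} Our bounds are not known to be tight when $w$ is below $\log^{2+\eta}n$ and $q_w$ is below the threshold of Theorem~\ref{thm:short}. For example, we do not know whether $w=\Theta(\log n)$ and $q_w=O(1)$ allow polylogarithmic reads.

\paragraph{Checkers without secrets.} Theorem~\ref{thm:lower} also covers checkers whose state is reliable but public. Our constructions need a secret key. Can the same trade-off be attained without one throughout the same range of parameters?

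\subsection{Further discussion about related work}

\paragraph{Memory checkers and RLDCs.} Naor and Rothblum \cite{NR09} showed that, against unbounded adversaries, the product of the state size and the number of bits probed must be $\Omega(n)$. A cryptographic assumption is therefore needed for our upper bounds. The use of RLDC techniques for memory checking is due to \cite{BKV24}, who built on the lower bounds of \cite{GL21,Gol23}. Those proofs classify positions by how often they are queried. Nearly optimal length bounds for general RLDCs were recently obtained in \cite{GGS26}.

\paragraph{Dynamic data structures.} Husfeldt and Rauhe \cite{HR03} extended the chronogram method to nondeterministic queries. Random stopping times and the guessing or sampling of an epoch's cells are familiar devices in this area; see \cite{PTa07,LWY20,Ko26}. Those bounds concern problems that are hard with an honest memory, because an answer depends on updates from every epoch. An array is trivial with an honest memory. In our setting it is soundness that makes a read visit the epochs, although its address was written in none of them.

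Worst-case versions of buffered trees appear in \cite{BDFJK20,DIN22}. Chan and P\u{a}tra\c{s}cu \cite{CP10} packed updates into words to obtain update time $\log^{1/2+\eta}n$ for dynamic ranking. The same balance of parameters underlies Theorem~\ref{thm:short}.

\subsection{Organization}
Section~\ref{sec:prelim} fixes conventions and proves two standard lemmas. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}. Section~\ref{sec:upper} proves Theorems~\ref{thm:seven} and~\ref{thm:short} and Corollary~\ref{cor:tight}.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$, and $\log$ is to base $2$. Entropy and mutual information are denoted by $\Ent$ and $\MI$. Asymptotic statements refer to $n\to\infty$.

A checker is required to work for $n^a$ operations, where $a\ge2$ is an arbitrary fixed constant. Constants in the upper bounds may depend on $a$. An adversary is efficient if its running time is polynomial in $n$ and in the length of the interaction.

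In the lower bound, logical cells may be single bits. The initial state and memory may come from an arbitrary setup procedure, which is not charged. The checker may use unlimited scratch space during an operation, and it may know the number of past operations. It also has free access to a read-only random string $\rho$ of any length, which may be secret or public. This covers random oracles.

In the upper bounds, the server's memory starts as all zeros. We write $\Adv_F$ for a bound on the advantage of efficient algorithms in distinguishing $F$, under a random key, from a random function. If one-way functions exist, then $\Adv_F$ can be made negligible with $\kappa=n^\delta$, for any constant $\delta>0$ \cite{GGM86,HILL99}.

The first lemma is the lower bound for ordinary membership tests to which we will reduce.

\begin{lemma}\label{lem:member}
Let $A_1,\dots,A_K$ be independent and uniform in $[n]$, and let $Y$ be independent of $(A_1,\dots,A_K)$. Let $Z$ be any random variable with $\Ent(Z)\le\eps^2K$. Let $J\in[K]$ and $A^*\in[n]$ be uniform, and independent of all these variables. Then every function $\varphi$ with values in $[0,1]$ satisfies
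\[
\E\,\varphi(Y,Z,A^*)\le\E\,\varphi(Y,Z,A_J)+\eps.
\]
\end{lemma}
\begin{proof}
By the independence assumptions,
\[
\sum_{j=1}^K\MI(A_j;Y,Z)\le\MI(A_1,\dots,A_K;Y,Z)=\MI(A_1,\dots,A_K;Z\mid Y)\le\eps^2K.
\]
By Pinsker's inequality, the statistical distance between $(Y,Z,A_j)$ and $(Y,Z,A^*)$ is at most $\sqrt{\MI(A_j;Y,Z)}$. By concavity, the average of these distances over $j$ is at most $\eps$.
\end{proof}

The second lemma is the known backlog bound for the greedy cup game \cite{DS87,ABFGGP03}. We include its short proof.

\begin{lemma}\label{lem:cup}
Start with $d$ empty buffers. In each round, at most $h$ items are added to the buffers arbitrarily. Then $h$ items are removed from a fullest buffer, or all of its items if it has fewer. After every round, every buffer holds at most $h(1+\ln d)$ items.
\end{lemma}
\begin{proof}
Let $\alpha_r=1+\sum_{j=r+1}^d1/j$. We show by induction that, after each round, any $r$ buffers hold at most $rh\alpha_r$ items in total. This suffices because $\alpha_1\le1+\ln d$.

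If the fullest buffer has fewer than $h$ items after the additions, the claim follows from $\alpha_r\ge1$. Otherwise exactly $h$ items are removed, so the total of any set that contains the chosen buffer has not grown. Now take $r$ buffers other than the chosen one. Together with it, they held at most $(r+1)h\alpha_{r+1}+h$ items after the additions. The chosen buffer was the fullest, so the other $r$ hold at most a fraction $r/(r+1)$ of this amount, which is $rh\alpha_r$.
\end{proof}

\section{Lower Bounds for General Memory Checkers}\label{sec:lower}

We first treat worst-case costs, without the dependence on $\lambda$. This case already answers the question about covert security. We then give the full proof of Theorem~\ref{thm:lower}.

\subsection{A warm-up: the lower bound for worst-case costs}

\begin{proposition}\label{prop:warm}
Consider a checker with completeness $c$, soundness error $s$, and worst-case cost $(q_r,q_w)$. Let $\eps\in(0,1)$ and $B=\lceil5q_ww/\eps^2\rceil+1$. If $T\ge1$ is an integer with $pB^T\le\eps n$, then $q_r\ge(c-s-2\eps)T$.
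\end{proposition}
\begin{proof}
Let $L_t=pB^t$. With an honest server, perform $L_T$ writes of the value $1$ at independent uniform addresses. Let $\sigma$ and $M$ be the resulting private state and server memory. For $t\in[T]$, \emph{epoch $t$} consists of the writes that are among the last $L_t$ but not among the last $L_{t-1}$. Let $E_t$ be the set of server cells that were last overwritten during epoch $t$. These sets are disjoint.

Next, read a fresh uniform address $A^*$. It has been written with probability at most $\eps$, so the read returns $0$ with probability at least $c-\eps$. Let $\pi_t$ be the probability that it probes a cell of $E_t$. Since $\sum_t\pi_t\le q_r$, it suffices to show that $\pi_t\ge c-s-2\eps$ for every $t$.

Let $A_1,\dots,A_K$ be the addresses written in epoch $t$, where $K=(B-1)L_{t-1}$. Let $Y$ consist of $\rho$ and the server memory at the start of the epoch. It is independent of these addresses. Let $Z$ consist of $\sigma$ and the list of cells overwritten after the epoch, with their contents in $M$. A listed cell takes at most $3w$ bits, including a continuation flag, so
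\[
\Ent(Z)\le p+1+3wq_wL_{t-1}\le5wq_wL_{t-1}\le\eps^2K.
\]
Let $M_t$ be the memory in $Y$, updated according to the list in $Z$. It agrees with $M$ outside $E_t$. Let $\varphi(Y,Z,i)$ be the probability that $\Rd(i)$, started in state $\sigma$ on the memory $M_t$, returns $0$.

A run on $M$ that avoids $E_t$ proceeds identically on $M_t$. Hence $\E\,\varphi(Y,Z,A^*)\ge c-\eps-\pi_t$. On the other hand, an adversary can serve the writes honestly, replace the memory by $M_t$, and request $\Rd(A_J)$ for a uniform $J\in[K]$. The correct answer is $1$, so $\E\,\varphi(Y,Z,A_J)\le s$. Lemma~\ref{lem:member} now gives $c-\eps-\pi_t\le s+\eps$.
\end{proof}

\subsection{Lower bounds for amortized costs and small soundness error}

Fix a checker with completeness $c$, soundness error $s$, and amortized cost $(q_r,q_w)$. Fix $\eps\in(0,1/4]$ and an integer $b$ with $0\le b\le n$. Set $q=q_r+q_w$ and
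\[
B=\left\lceil\frac{16qw}{\eps^3}\right\rceil+1,\qquad
T=\left\lfloor\log_B\frac{\eps^2n}{2p}\right\rfloor,\qquad
L_t=pB^t,\qquad
N=\left\lceil\frac{L_T}{\eps}\right\rceil,\qquad
k=\left\lceil\frac{q_w}{\eps q_r}\right\rceil.
\]
Assume that $T\ge1$. Then $N\le2L_T/\eps\le\eps n$ and $k+1\le B\le n$.

\paragraph{The experiment.} Run $N$ rounds with an honest server. A round consists of one write of the value $1$, followed by $k$ reads. All addresses are independent and uniform. There are at most $n^2$ operations in total.

Independently choose a uniform $\tau\in\{L_T,\dots,N\}$ and a uniform $j\in[k]$. The \emph{target read} is the $j$-th read of round $\tau$. Let $A^*$ be its address and $X$ its number of probes. Let $\sigma$ and $M$ be the private state and the server memory just before it. Note that $A^*$ is uniform and independent of $\tau$, $j$, and everything that precedes the target read.

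For $t\in[T]$, epoch $t$ consists of rounds $\tau-L_t+1,\dots,\tau-L_{t-1}$. It contains $K_t=(B-1)L_{t-1}$ writes. We define the following objects.
\begin{itemize}
\item $E_t$ is the set of server cells whose last overwrite before the target read took place in epoch $t$, during an operation of either kind. The number of cells of $E_t$ that the target read probes is $X_t$.
\item $Y_t$ consists of $\tau$, $j$, $\rho$, and the server memory at the start of epoch $t$.
\item $Z_t$ consists of $\sigma$ and the list of cells overwritten between the end of epoch $t$ and the start of the target read, with their contents in $M$.
\item The \emph{hybrid} $M_t$ is the memory in $Y_t$, updated according to the list in $Z_t$.
\end{itemize}
The sets $E_t$ are disjoint, so $\sum_tX_t\le X$. A cell outside $E_t$ is either listed in $Z_t$ or has not been overwritten since the epoch began. Hence $M_t$ agrees with $M$ outside $E_t$. Finally, the $K_t$ addresses written in the epoch are independent and uniform, and they are independent of $Y_t$.

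The first claim turns the amortized guarantee into the two estimates that we need.

\begin{claim}\label{clm:cost}
We have $q_r\ge(1-2\eps)\E X$, and $\Ent(Z_t)\le\eps^2K_t$ for every $t\in[T]$.
\end{claim}
\begin{proof}
Let $Q=q_w+kq_r$. The choice of $k$ gives $Q/k\le(1+\eps)q_r$ and $Q\le2q/\eps$. The whole experiment takes at most $NQ$ probes in expectation, and $\tau$ has at least $(1-\eps)N$ possible values. Therefore
\[
\E X\le\frac{NQ}{(1-\eps)Nk}\le\frac{1+\eps}{1-\eps}\,q_r\le\frac{q_r}{1-2\eps}.
\]
A given round belongs to the window $\tau-L_{t-1}+1,\dots,\tau$ for at most $L_{t-1}$ values of $\tau$. So the expected number of probes in this window is at most $QL_{t-1}/(1-\eps)\le4qL_{t-1}/\eps$. Every cell listed in $Z_t$ is probed in the window. Encode $Z_t$ by $\sigma$, then a flag bit, an address, and a word for each listed cell, and then a terminating bit. This code is prefix-free, so its expected length bounds the entropy:
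\[
\Ent(Z_t)\le p+1+\frac{12qwL_{t-1}}{\eps}\le\frac{16qwL_{t-1}}{\eps}\le\eps^2K_t.\qedhere
\]
\end{proof}

\paragraph{The attack.} The adversary $\mathcal A_t$ chooses $\tau$, $j$, and the addresses as in the experiment. It serves all operations before the target read honestly. It then does the following.
\begin{enumerate}
\item It replaces the server memory by $M_t$.
\item It draws $b$ independent uniform pairs (address, word) from $\{0,1\}^w\times\{0,1\}^w$, and stores each word at its address. Call the resulting memory $\widetilde M_t$.
\item It picks a uniformly random write of epoch $t$ and requests a read of that write's address $A'$. It serves this read from $\widetilde M_t$.
\end{enumerate}
The adversary is efficient, and it needs neither $\sigma$ nor $\rho$. Let $s_t$ be the probability that its last read returns $0$. The correct answer is $1$. Applying soundness to the adversary that picks $t$ uniformly and runs $\mathcal A_t$, we get
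\begin{equation}\label{eq:sound}
\sum_{t=1}^Ts_t\le sT.
\end{equation}

The next lemma is the main step. It shows that the attack succeeds if honest reads can manage with $b$ cells from the epoch.

\begin{lemma}\label{lem:epoch}
Let $G_t$ be the event that, in the honest experiment, the target read returns $0$ and $X_t\le b$. Then $\Pr[G_t]\le4^{wb}s_t+\eps$.
\end{lemma}
\begin{proof}
Let $\psi(Y_t,Z_t,i)$ be the probability that $\Rd(i)$, started in state $\sigma$ on the memory $\widetilde M_t$, returns $0$. The probability is over the $b$ pairs and the fresh coins of the read. This is well defined because $(Y_t,Z_t)$ determines $\sigma$, $\rho$, $M_t$, and the number of past operations. By definition, $s_t=\E\,\psi(Y_t,Z_t,A')$.

Run $\Rd(A^*)$ on both $M$ and $\widetilde M_t$, with the same coins. Fix an outcome of the honest experiment that lies in $G_t$. List the cells of $E_t$ that the target read probes, with their contents in $M$. Pad the list to length $b$ by repeating an arbitrary cell with its content in $M$. With probability $4^{-wb}$, the random pairs are exactly this list. In that case $\widetilde M_t$ agrees with $M$ on every cell that the honest run probes. By induction on the probes, the two runs then coincide, and both return $0$. The coins and the pairs are independent of $(Y_t,Z_t,A^*)$, so we obtain
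\[
\psi(Y_t,Z_t,A^*)\ge4^{-wb}\Pr[G_t\mid Y_t,Z_t,A^*].
\]
Let $\varphi=\min\{1,4^{wb}\psi\}$. This function takes values in $[0,1]$, and $\varphi(Y_t,Z_t,A^*)\ge\Pr[G_t\mid Y_t,Z_t,A^*]$. By Claim~\ref{clm:cost} we may apply Lemma~\ref{lem:member}, which yields
\[
\Pr[G_t]\le\E\,\varphi(Y_t,Z_t,A^*)\le\E\,\varphi(Y_t,Z_t,A')+\eps\le4^{wb}s_t+\eps.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:main}
If $T\ge1$, then $q_r\ge(1-2\eps)(b+1)\big(c-4^{wb}s-2\eps\big)T$.
\end{proposition}
\begin{proof}
The address $A^*$ has been written before the target read with probability at most $N/n\le\eps$. So the target read returns $0$ with probability at least $c-\eps$. By Lemma~\ref{lem:epoch},
\[
\Pr[X_t>b]\ge c-\eps-\Pr[G_t]\ge c-4^{wb}s_t-2\eps.
\]
Summing over $t$ and using \eqref{eq:sound} gives
\[
\E X\ge(b+1)\sum_{t=1}^T\Pr[X_t>b]\ge(b+1)\big(c-4^{wb}s-2\eps\big)T.
\]
Claim~\ref{clm:cost} completes the proof.
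\end{proof}

It remains to choose $\eps$ and $b$. We restate the theorem for convenience.

\lowerbound*
\begin{proof}
Take $\eps=\gamma/4$. Then
\[
T=\left\lfloor\frac{\log(n/p)-O_\gamma(1)}{\log(qw)+O_\gamma(1)}\right\rfloor.
\]
Since $\log n\le qw\le(n/p)^{1/2}$, for large $n$ we have $T\ge1$ and $T=\Omega(\log(n/p)/\log(qw))$.

If $\lambda<\log(4/\gamma)$, take $b=0$, so that $c-4^{wb}s-2\eps\ge\gamma/2$. Otherwise take $b=\lfloor(\lambda-\log(4/\gamma))/(2w)\rfloor$. Then $4^{wb}s\le\gamma/4$, and $c\ge\gamma$ gives $c-4^{wb}s-2\eps\ge\gamma/4$. In both cases $b\le n$ and $b+1=\Omega_\gamma(1+\lambda/w)$. The first statement follows from Proposition~\ref{prop:main}.

For the second statement, take $b=0$. For each fixed $\eps$, we have $T=(1-o(1))\log(n/p)/\log(qw)$, because both $qw$ and this ratio tend to infinity. Apply Proposition~\ref{prop:main} and let $\eps$ tend to $0$.
\end{proof}

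\section{Memory Checker Constructions}\label{sec:upper}

Theorems~\ref{thm:seven} and~\ref{thm:short} come from a single construction. Its parameters are positive integers $f,g,h,S,P$. It uses $S$ layers of trees of height $h$, together with $P$ private counters. A tree node occupies $g$ cells, and each cell describes $f$ children, so the degree is $d=fg$. Counters have $\nu=\lceil a\log n\rceil+1$ bits.

\paragraph{Authenticated cells.} The cell at address $\alpha$ holds a \emph{version} $v$, a \emph{payload} $m$, and the $\lambda$-bit tag $F(\alpha,v,m)$, computed under a private key. When the checker stores such a cell, we say that it \emph{signs} the triple $(\alpha,v,m)$.

To \emph{open} a cell, the checker fetches it and verifies the tag. For version $0$ it instead verifies that the payload is all zeros, and we regard these initial triples as signed. The zero payload represents zero counters and empty lists. To open a cell \emph{at version $v$}, the checker also verifies that the version equals $v$. If a verification fails, or if some data is malformed or does not fit its field, the checker \emph{halts}: it makes no more probes and answers $\bot$ from then on.

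\subsection{Buffered counter trees}

Let $\Gamma=\{0,\dots,d-1\}$. A counter tree supports $\Inc(y)$ for $y\in\Gamma^h$, and it can report how often each $y$ has been incremented. Its \emph{nodes} are the strings over $\Gamma$ of length less than $h$, and the root is the empty string. The strings of length $h$ are its \emph{leaves}. A pending increment of $y$ is stored as a copy of $y$, called an \emph{item}.

For each child $u'$ of a node $u$, the cells of $u$ contain a \emph{record}. The record consists of an integer $z(u')$ and a multiset $\buf(u')$ of items with prefix $u'$. The tree has one further cell, its \emph{header}. The payload of the header consists of a multiset of items, called the \emph{inbox}, and a \emph{cursor}. The cursor is either empty or a triple $(u,e,R)$, where $u$ is a node, $e$ is the version of its cells, and $R$ is a batch of items with prefix $u$.

The operation $\Inc(y)$ proceeds as follows.
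\begin{enumerate}
\item Open the header, accepting whichever version $v$ it has.
\item If $h$ divides $v$, set the cursor to $(\text{root},v/h,\text{inbox})$ and empty the inbox.
\item Add $y$ to the inbox. Let $(u,e,R)$ be the cursor.
\item Open the $g$ cells of $u$ at version $e$. Move each item of $R$ to the buffer of the child of $u$ that is its prefix. Let $u'$ be the child with the fullest buffer, taking the smallest child in case of a tie. Remove $\min\{h,|\buf(u')|\}$ items from $\buf(u')$ by a fixed rule, and call them $R'$.
\item If $u'$ is a node, set the cursor to $(u',z(u'),R')$ and then add $1$ to $z(u')$. If $u'$ is a leaf, add $|R'|$ to $z(u')$ and empty the cursor.
\item Store the $g$ cells of $u$ with version $e+1$, and the header with version $v+1$.
\end{enumerate}
To use only $O(1)$ words of scratch space for cell contents, we make two passes over the cells of $u$. The first pass finds $u'$. The second opens each cell again at version $e$, updates it, and stores it. An increment therefore takes $3g+2$ probes.

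\begin{lemma}\label{lem:invariant}
With an honest server, the following hold after $v$ increments.
\begin{enumerate}
\item The header has version $v$, and the cells of the root have version $\lceil v/h\rceil$. The cells of any other node $u$ have version $z(u)$, unless the cursor points to $u$. In that case they have version $z(u)-1$, which is the version recorded in the cursor.
\item The number of increments of a leaf $y$ equals $z(y)$ plus the number of copies of $y$ in the inbox, in the cursor's batch, and in the buffers of the nonempty prefixes of $y$.
\item The inbox and the batch each hold at most $h$ items. Every buffer holds at most $h(1+\ln d)$ items, and is empty if $h=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Group the increments into consecutive phases of length $h$. The $j$-th increment of a phase processes a node of depth $j-1$. The last one reaches a leaf and empties the cursor, so Step 2 never discards a batch.

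The root is stored once per phase, at the first increment. For any other node $u$, the number $z(u)$ grows by one exactly when the cursor moves to $u$, and the cells of $u$ are stored exactly at the following increment. This proves the first statement by induction.

Each increment of $y$ creates one item. This item moves only along the path to $y$, and it disappears exactly when it is counted in $z(y)$. This proves the second statement.

The inbox receives $h$ items between consecutive times that it is emptied, so every batch has at most $h$ items. Each visit to a node is therefore one round of the game in Lemma~\ref{lem:cup}, played on the buffers of its children. If $h=1$, an item that enters a buffer leaves it in the same step. This proves the third statement.
\end{proof}

The operation $\Cnt(y,v)$ is given the total number $v$ of increments of the tree. It opens the header at version $v$ and walks from the root to $y$. At each node, it opens the one cell that holds the record of the next child, at the version prescribed by Lemma~\ref{lem:invariant}(1). That version is known from the header and the previous record. Finally, it returns the sum in Lemma~\ref{lem:invariant}(2). This takes $h+1$ probes and modifies nothing.

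\subsection{The checker and its analysis}

Suppose that $Pd^{Sh}\ge n$. Number the logical addresses from $0$ to $n-1$. Write an address $i$ as $(i_0,y_1,\dots,y_S)$, where $i_0=\lfloor i/d^{Sh}\rfloor<P$, and where $y_1,\dots,y_S\in\Gamma^h$ are the remaining base-$d$ digits, most significant first. The server holds a counter tree for every prefix $(i_0,y_1,\dots,y_{j-1})$ of an address, where $j\in[S]$. It also holds a \emph{data cell} for every address. The private state consists of the key, one counter for each value of $i_0$, and a bit that records whether the checker has halted.

\begin{description}
\item[$\Wr(i,x)$.] Add $1$ to the private counter of $i_0$. For each $j\in[S]$, run $\Inc(y_j)$ on the tree of $(i_0,y_1,\dots,y_{j-1})$. Open the data cell of $i$, accepting whichever version $v$ it has. Store $x$ in it with version $v+1$.
\item[$\Rd(i)$.] Let $v_0$ be the private counter of $i_0$. For $j=1,\dots,S$, compute $v_j=\Cnt(y_j,v_{j-1})$ on the tree of $(i_0,y_1,\dots,y_{j-1})$. Open the data cell of $i$ at version $v_S$, and return its payload.
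\end{description}

We now consider a dishonest server. A \emph{forgery} occurs if the checker accepts a triple that it has not previously signed.

\begin{claim}\label{clm:forge}
If $F$ is replaced by a random function, a forgery occurs with probability at most $2^{-\lambda}$.
\end{claim}
\begin{proof}
Consider the first time that the checker receives an unsigned triple. If its version is $0$, it is rejected. Otherwise, the function has so far been evaluated only on signed triples, so the supplied tag is correct with probability $2^{-\lambda}$. After a rejection the checker halts, so there is no second attempt.
\end{proof}

Call each counter tree and each data cell a \emph{unit}, and regard a data cell as its own header. Let $N_U$ be the number of writes so far that have used the unit $U$. Say that $U$ is \emph{intact} if each of these writes accepted a header whose version equals the number of earlier writes that used $U$. The following lemma explains why a write need not check freshness.

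\begin{lemma}\label{lem:intact}
Consider a moment between operations at which no forgery has occurred and the checker has not halted.
\begin{enumerate}
\item If $U$ is intact, the signed triples for its cells are exactly those of the honest execution of the same operations. In particular, each address and version has at most one signed payload.
\item If $U$ is not intact, every signed version of its header is smaller than $N_U$.
\end{enumerate}
\end{lemma}
\begin{proof}
The work that a write performs on $U$ depends only on the operation and on the cells of $U$ that it opens. No other work signs a cell of $U$. In the honest execution, each store raises the version of its cell by one, so the address and version determine the payload.

We prove the first statement by induction on the writes that use $U$. Such a write accepts a signed header with the correct version, and this must be the honest header. It therefore requests the same cells at the same versions as in the honest execution. It receives the same payloads, and it signs the same triples.

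For the second statement, let $v^*$ be the largest signed version of the header. Each write that uses $U$ signs one header, whose version exceeds a previously signed version by one. So the write raises $v^*$ by at most one, while it raises $N_U$ by exactly one. Hence $N_U-v^*$, which starts at $0$, never decreases. Consider the first write that violates intactness, and let $N'$ be the value of $N_U$ before it. This write accepts a version that is at most $N'$ and different from $N'$. So it signs a version at most $N'$. Afterwards $N_U-v^*\ge1$, and this remains true.
\end{proof}

\begin{proposition}\label{prop:construction}
There is a constant $C_0$ such that the following holds. Suppose that $2\le d\le n$, $Pd^{Sh}\ge n$, $gSh\le n$, $w\ge4\lambda$, and
\begin{equation}\label{eq:word}
w\ge C_0f\Big(\log n+\big((h-1)\log d\big)^2\Big).
\end{equation}
Then the checker is $\lambda$-secure. It has $\kappa+P\nu+1$ bits of private state and uses $O(n)$ server cells. A read makes at most $S(h+1)+1$ probes, and a write at most $S(3g+2)+2$.
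\end{proposition}
\begin{proof}
The state size and the probe counts follow from the description.

\emph{Space.} An item takes $h\lceil\log d\rceil$ bits. By Lemma~\ref{lem:invariant}(3), a record or a header payload takes $O(\log n+(h\log d)^2)$ bits if $h\ge2$, and $O(\log n)$ bits if $h=1$. For large $C_0$, condition \eqref{eq:word} thus lets each version and each payload fit in $w/4$ bits. The same is true of a tag.

We allocate only the nodes that are prefixes of actual addresses. The honest cursor visits no others, since it moves to a child with a nonempty buffer or to the smallest child. Deleting the last $j$ digits of an address leaves $\lceil n/d^j\rceil$ possible prefixes. So the number of cells is at most
\[
n+(g+1)\sum_{j=1}^{Sh}\lceil n/d^j\rceil\le n+(g+1)(2n/d+Sh)=O(n).
\]

\emph{Completeness.} Let $U_0,\dots,U_S$ be the units used by address $i$, ending with its data cell. The private counter gives $v_0=N_{U_0}$. The number of increments of $y_j$ in $U_{j-1}$ is $N_{U_j}$. With an honest server, Lemma~\ref{lem:invariant} shows that every verification succeeds and that $v_j=N_{U_j}$ for every $j$. So the read returns the current value.

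\emph{Soundness.} Suppose that no forgery occurs, and consider a read that does not return $\bot$. Again $v_0=N_{U_0}$. Assume that $v_j=N_{U_j}$. The read accepts a header of $U_j$ with this version, so $U_j$ is intact by Lemma~\ref{lem:intact}(2). By Lemma~\ref{lem:intact}(1), the read obtains the honest header, and then, one after another, the honest cells on its path in $U_j$. If $j<S$, it follows that $v_{j+1}=N_{U_{j+1}}$. If $j=S$, it follows that the read returns the current value.

By Claim~\ref{clm:forge}, the soundness error with a random function is at most $2^{-\lambda}$. A distinguisher with oracle access to the function can simulate the adversary and the checker, and can recognize a wrong answer. Hence using $F$ adds at most $\Adv_F$ to the error.
\end{proof}

\subsection{Choosing the parameters}

In both theorems we take $P=\lfloor(p-\kappa-1)/\nu\rfloor$, which is at least $p/(2\nu)$ by \eqref{eq:standing}. Given $d$, let $H=\lceil\log(n/P)/\log d\rceil$. The requirement $Pd^{Sh}\ge n$ becomes $Sh\ge H$. We have
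\begin{equation}\label{eq:height}
(H-1)\log d\le\log n,\qquad H\le\frac{\log(n/p)+\log(2\nu)}{\log d}+1.
\end{equation}
All our choices have $g\le d\le q_ww\le n^{1/5}$ and $Sh\le2H$. So the conditions $d\le n$ and $gSh\le n$ hold for large $n$.

\sevenprobes*
\begin{proof}
Take
\[
S=1,\qquad g=\left\lfloor\frac{q_w-4}{3}\right\rfloor,\qquad f=\left\lfloor\frac{w}{2C_0\log^2n}\right\rfloor,\qquad h=H.
\]
Then $g\ge q_w/9$, and $f\ge2$ for large $n$. The first part of \eqref{eq:height} gives \eqref{eq:word}. By Proposition~\ref{prop:construction}, a write makes at most $3g+4\le q_w$ probes, and a read at most $H+2$. Since $w\ge\log^{2+\eta}n$,
\[
\log d\ge\log(q_ww)-2\log\log n-O(1)=\Omega_\eta(\log(q_ww)).
\]
In particular, $\log(2\nu)/\log d=O_\eta(1)$. The bound on $q_r$ now follows from the second part of \eqref{eq:height}.
\end{proof}

\shortwords*
\begin{proof}
First suppose that $w\ge4\lambda$. In this case we use only the weaker hypothesis $q_w\ge C'(1+\log^{1+\eta}n/\sqrt w)$, for a large constant $C'$. By Theorem~\ref{thm:seven} we may assume that $w<\log^{2+\eta}n$, and then $q_w\ge C'\log^{\eta/2}n$. Let $\beta=\sqrt{w/(2C_0)}$ and $S^*=2+(\log n)/\beta$. Take
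\[
f=1,\qquad g=d=\left\lfloor\frac{q_w}{7S^*}\right\rfloor,\qquad
h=\min\left\{H,\ 1+\left\lfloor\frac{\beta}{\log d}\right\rfloor\right\},\qquad
S=\left\lceil\frac Hh\right\rceil.
\]
The two lower bounds on $q_w$ give $d\ge\log^{\eta/2}n$ when $C'$ is large. Since $q_w\le14dS^*=O(d\log n)$ and $w\le\log^3n$, it follows that $\log d=\Omega_\eta(\log(q_ww))$. Condition \eqref{eq:word} holds because $(h-1)\log d\le\beta$ and $w\ge2C_0\log n$.

If $h=H$, then $S=1$. Otherwise $h\ge\beta/\log d$, and \eqref{eq:height} gives $S\le H/h+1\le(\log n)/\beta+2$. In both cases $S\le S^*$, so a write makes at most $S(3d+2)+2\le7dS^*\le q_w$ probes. Since $h\le H$, we have $Sh\le2H$. A read therefore makes at most $4H+1=O_\eta(\log(n/p)/\log(q_ww))$ probes.

Now suppose that $w<4\lambda$. Treat each group of $r=\lceil4\lambda/w\rceil$ cells as one cell of $w'=rw$ bits, and allow $q_w'=\lfloor q_w/r\rfloor$ probes to such cells per write. We have $r\le4(1+\lambda/w)$ and $q_ww/2\le q_w'w'\le q_ww$. For $C\ge8C'$, the first case applies to $w'$ and $q_w'$. Each of its probes takes $r$ actual probes, which gives the stated costs. The $O(rn)=O(n^2)$ actual cells have addresses of at most $w$ bits.
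\end{proof}

Finally, we compare the two sides.

\tradeoff*
\begin{proof}
The upper bounds are Theorems~\ref{thm:seven} and~\ref{thm:short}. For the lower bounds, we may assume that $q_r\le(1+\lambda/w)\log n$, since otherwise there is nothing to prove. Under the hypotheses of either theorem, $1+\lambda/w\le q_w$. So $q_r\le q_ww$, and for large $n$,
\[
qw\le2(q_ww)^2\le(n/p)^{1/2}.
\]
Thus $\log(qw)=O(\log(q_ww))$. Theorem~\ref{thm:lower}, with $\gamma=1/6$ and with $\lambda-1$ in place of $\lambda$, gives the first statement.

In the setting of the second statement, $\lambda\le w/4$, so $q_r=O(\log n)$. Hence $\log(qw)=\log(q_ww)+O(\log\log n)=(1+o(1))\log(q_ww)$. Also $c-s=1-o(1)$. The last statement of Theorem~\ref{thm:lower} completes the proof.
\end{proof}

\end{document}
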